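\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathcal T}
\newcommand{\one}{\mathbf 1}

\title{Packing Large Graphs into Almost All of a Random Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the threshold for approximately decomposing a random graph into spanning graphs of bounded degree. Let $\Delta\ge2$ and $\eps>0$, and let $H_1,\dots,H_t$ be graphs on $n$ vertices with maximum degree at most $\Delta$ and with at most $(1-\eps)p\binom n2$ edges in total. We show that $G_{n,p}$ with high probability contains edge-disjoint copies of $H_1,\dots,H_t$ as soon as $p\ge Cn^{-2/(\Delta+2)}$. This is best possible up to the constant $C$, and it answers a question of Kim, K\"uhn, Osthus and Tyomkyn for random hosts. For grids and bounded degree triangulations, we show that an approximate decomposition appears within a constant factor of the threshold for a single copy.
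\end{abstract}

\section{Introduction}

The random graph $G_{n,p}$ has vertex set $[n]$ and contains each of the $N=\binom n2$ pairs independently with probability $p$. An event holds \emph{with high probability} (whp) if its probability tends to $1$ with $n$. A central theme of the subject is to find the values of $p$ for which $G_{n,p}$ whp contains a given large graph.

Let $\mathcal H(n,\Delta)$ be the family of graphs on $[n]$ with maximum degree at most $\Delta$. For a single $H\in\mathcal H(n,\Delta)$ much is known. Riordan \cite{Rio00} gave a second moment bound in terms of
$$\gamma(H)=\max\left\{\frac{e(S)}{v(S)-2}: S\subseteq H,\ v(S)\ge3\right\}.$$
Johansson, Kahn and Vu \cite{JKV} found the threshold for a $K_{\Delta+1}$-factor, which is $n^{-2/(\Delta+1)}$ times a power of $\log n$. Ferber, Luh and Nguyen \cite{FLN} showed that this probability suffices for every almost-spanning $H$ when $\Delta\ge5$. Frankston, Kahn, Narayanan and Park \cite{FKNP} removed both restrictions.

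It is natural to ask next for as many edge-disjoint copies as the number of edges allows. We say that $H_1,\dots,H_t$ \emph{pack} into $G$ if $G$ contains pairwise edge-disjoint copies of them. For dense hosts, Kim, K\"uhn, Osthus and Tyomkyn proved a packing theorem for quasirandom graphs, which has the following consequence.

\begin{theorem}[{\cite[Theorem 1.2]{KKOT}}]\label{thm:dense}
Fix $\Delta$ and $\eps,p_0>0$, and let $p\ge p_0$. If $H_1,\dots,H_t\in\mathcal H(n,\Delta)$ have at most $(1-\eps)pN$ edges in total, then whp they pack into $G_{n,p}$.
\end{theorem}

They asked whether an analogue holds when the density tends to zero. For random hosts the question is the following.

\begin{problem}\label{prob}
How small can $p=p(n)$ be in Theorem \ref{thm:dense}?
\end{problem}

The dense theorem has a shorter proof by Ehard and Joos \cite{EJ}, and an analogue for degenerate graphs by Allen, B\"ottcher, Hladk\'y and Piguet \cite{ABHP}. Work on sparse hosts has concerned special families. Packings of Hamilton cycles are very well understood \cite{KKO,KS}. Bal, Frieze, Krivelevich and Loh \cite{BFKL} treated tree factors, and Ferber and Samotij \cite{FS} treated spanning trees, in both cases down to polylogarithmic average degree. Graphs of bounded order can be packed by the nibble method \cite{FR}. We know of no published result that covers arbitrary members of $\mathcal H(n,\Delta)$ for a polynomially small $p$.

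We solve Problem \ref{prob} for every $\Delta\ge2$.

\begin{theorem}\label{thm:main}
For every integer $\Delta\ge2$ and every $\eps>0$ there is a $C$ such that the following holds for $p\ge Cn^{-2/(\Delta+2)}$. If $H_1,\dots,H_t\in\mathcal H(n,\Delta)$ have at most $(1-\eps)pN$ edges in total, then whp they pack into $G_{n,p}$.
\end{theorem}

The order of magnitude cannot be improved. The expected number of copies of $K_{\Delta+1}$ in $G_{n,p}$ is of order $pn^2(np^{(\Delta+2)/2})^{\Delta-1}$. So if $p=o(n^{-2/(\Delta+2)})$, then whp copies of $K_{\Delta+1}$ cover only $o(pn^2)$ edges.

For graphs without dense spots we obtain a packing version of Riordan's theorem.

\begin{theorem}\label{thm:sparse}
For every integer $\Delta$, real $d\ge2$ and $\eps>0$ there is a $C$ such that the following holds for $p\ge Cn^{-1/d}$. If $H_1,\dots,H_t\in\mathcal H(n,\Delta)$ have at most $(1-\eps)pN$ edges in total and $\gamma(H_i)\le d$ for all $i$, then whp they pack into $G_{n,p}$.
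\end{theorem}

This applies to square grids with $d=2$, to bounded degree planar triangulations with $d=3$, and to the $d$th power of a Hamilton path for $d\ge3$. These graphs have $dn-O(\sqrt n)$ edges, so by the first moment even one copy requires $p=\Omega(n^{-1/d})$. For them, one copy and an approximate decomposition have the same threshold.

In both theorems the family is fixed before $G_{n,p}$ is sampled. We do not prove that one sample packs all families simultaneously, as it does in the dense case. (For recent progress on universality without packing, see \cite{Univ}.)

\medskip
{\bf Outline of the proof.} Our starting point is the idea of Ferber, Luh and Nguyen \cite{FLN}. The parts of a bounded degree graph that are too dense for a Riordan-type moment calculation are small and can be isolated, and the dense and sparse parts can then be supplied by independent rounds of exposure. In \cite{FLN} the dense parts are attached by a hypergraph matching theorem, which needs a constant factor of spare room. We have no such room. We therefore treat each dense part as a single hyperedge, somewhat as in \cite{GM} (Section \ref{sec:par}).

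In Section \ref{sec:sparse} we remove a copy of $H$ from a random sequence of hyperedges so that what remains is again \emph{exactly} a random sequence, and almost nothing else is lost. This step can be repeated for $H_1,\dots,H_t$. To carry it out, we plant $H$ in a long sequence and simulate the planted sequence by rejection sampling. Planting is used for embedding problems in \cite{MNSZ}, and the simulation is in the spirit of online sprinkling \cite{FV,FS} and of the couplings in \cite{DFRS,PT}.

In Section \ref{sec:dense} we convert almost all edges of a random graph into independent random copies of the dense parts. For cliques this is related to the couplings of Riordan \cite{Rio22} and Heckel \cite{Hec}, which work near the much smaller clique-factor threshold. At our density some pairs lie in far more cliques than average, and handling them is what avoids a logarithmic loss.

\subsection{Notation}
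We identify graphs on $[n]$ with their edge sets, and write $(n)_a=n(n-1)\cdots(n-a+1)$. We let $m_2(F)$ be the maximum of $(e(S)-1)/(v(S)-2)$ over $S\subseteq F$ with $v(S)\ge3$, and put $m_2(K_2)=0$. Throughout, $n$ is large, and implicit constants may depend on all fixed parameters.

\section{Auxiliary results}

\subsection{Probabilistic tools}

We use the following consequence of the Kim--Vu inequality \cite{KV}.

\begin{theorem}\label{thm:KV}
Let $P$ be a multilinear polynomial of bounded degree, with nonnegative coefficients, in the edge indicators of $G_{n,q}$. Suppose that $\E P=O(1)$ and that, for some constant $c>0$, every partial derivative of positive order has expectation $O(n^{-c})$. Then $P\le \E P+o(1)$ with probability $1-n^{-\omega(1)}$.
\end{theorem}

We also use Strassen's theorem \cite{Str}, in a form that follows from the max-flow min-cut theorem.

\begin{theorem}\label{thm:Str}
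Let $G,G'$ be random graphs on $[n]$ with $\E f(G)\le\E f(G')+\eta$ for every increasing function $f$ with values in $[0,1]$. Then there is a coupling with $\P[G\not\subseteq G']\le\eta$.
\end{theorem}

The BK inequality \cite{BK} says that the probability that given increasing events have pairwise edge-disjoint witnesses in $G_{n,q}$ is at most the product of their probabilities. The sunflower lemma \cite{ER} says that among more than $r!a^r$ distinct sets of size $r$ there are $a$ whose pairwise intersections all coincide.

\subsection{Partitioning the graphs}\label{sec:par}

A \emph{tile} is a connected graph $F$ on at least two vertices. Let $\Omega_F$ be the set of injections $V(F)\to[n]$. We view its elements as labelled copies of $F$ in $K_n$, and say that they have \emph{type} $F$. For a family $K$ of such copies, of any types, put
$$\rho(K)=v\Big(\bigcup K\Big)-2-\sum_{b\in K}(v(b)-2).$$
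We call $K$ \emph{connected} if its union is connected.

\begin{definition}
Let $\T$ be a finite set of tiles. A \emph{$\T$-tiling} of a graph $H$ on $[n]$ is a family of labelled copies of members of $\T$, called \emph{blocks}, whose edge sets partition $E(H)$. The tiling is \emph{$d$-sparse} if $|K|\le d\rho(K)$ for every connected family $K$ of at least two blocks.
\end{definition}

If $\gamma(H)\le d$, then the tiling by single edges is $d$-sparse. In general we must contract the dense spots.

\begin{lemma}\label{lem:par}
Let $\Delta\ge2$ and $d=(\Delta+2)/2$. There is a finite set $\T$, consisting of $K_{\Delta+1}$ and of tiles $F$ with $m_2(F)<d$, such that every $H\in\mathcal H(n,\Delta)$ has a $d$-sparse $\T$-tiling.
\end{lemma}

\begin{proof}
Every copy of $K_{\Delta+1}$ is a component of $H$. We make it a block and disregard it from now on.

If $\Delta\ne3$, make every remaining edge a block. Consider a subgraph with $v\ge3$ vertices and $e$ edges. We need $2e\le(\Delta+2)(v-2)$. For $v\ge\Delta+2$ this follows from $2e\le\Delta v$. For $v=\Delta+1$ it follows from $2e\le\Delta(\Delta+1)-2$. For $3\le v\le\Delta$ we have $\Delta\ge4$, and it follows from $2e\le v(v-1)$.

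Let $\Delta=3$. Two triangles that meet form a \emph{diamond} $K_4-e$, and the vertices of a diamond lie in no further triangle. If the two nonadjacent vertices of a diamond have a common neighbour outside it, add that vertex and its two edges to the diamond. The added vertex lies in no triangle and is added to only one diamond. The \emph{large} blocks are these (possibly enlarged) diamonds and the remaining triangles. All other edges are single blocks.

The large blocks are induced and vertex-disjoint, and they have $m_2=2$. At most three edges leave each of them, and no outside vertex has two neighbours in one of them. Let a connected family $K$, with $|K|\ge2$, have $s$ large blocks, $f$ single edges, and $u$ vertices outside these large blocks. We need
$$2(s+f)\le5(2s+u-2).$$
Since $2f\le3s+3u$, this holds when $5s+2u\ge10$. If $s=1$ and $u\in\{1,2\}$, it follows from $f\le2u-1$. If $s=0$ and $u\in\{3,4\}$, it follows from $f\le2u-4$, as the single edges contain no triangle. There are no other cases.
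\end{proof}

\subsection{Extracting a graph with a ``sparse'' tiling}\label{sec:sparse}

An \emph{$F$-stream} is an infinite sequence of independent uniform elements of $\Omega_F$. A \emph{supply} is a family of independent streams, one for each $F\in\T$. To \emph{thin} a supply is to delete finitely many entries, by a possibly randomized rule, in such a way that the remaining entries again have the distribution of a supply. Given a tiling, let $h_F$ be its number of blocks of type $F$, and let $h=\sum_Fh_F$. The following is our key lemma.

\begin{lemma}\label{lem:key}
Fix $\Delta$, $d\ge2$ and $\T$. There are $C_1,\eta>0$ such that the following holds with $m=\lceil C_1n^{2-1/d}\rceil$. Let $H\in\mathcal H(n,\Delta)$ have a $d$-sparse $\T$-tiling. From a supply one can construct a uniformly random permutation $\varphi$ of $[n]$ and a thinning such that:
\begin{enumerate}[(i)]
\item the thinned supply is independent of $\varphi$;
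\item the $F$-stream loses $h_F+r_F$ entries, where $r_F\ge0$ and $\E r_F\le n^{-\eta}h_F$;
\item for every block $b$ of type $F$, the copy $\varphi\circ b$ is among the first $m+r_F$ entries of the original $F$-stream.
\end{enumerate}
The same holds if $\T=\{K_2\}$ and $H$ consists of isolated vertices and a fixed graph $J$ with $m_2(J)<d$. The constants then also depend on $J$.
\end{lemma}

In both cases $h\le\Delta n$, each vertex lies in at most $\Delta$ blocks, and there is a constant $0<c\le1/2$ such that every connected family $K$ of $\ell\ge2$ blocks satisfies
\begin{equation}\label{eq:sparse}
n^{-\rho(K)}\le n^{-c}n^{-(\ell-1)/d}\qquad\text{and}\qquad h^2n^{-2-\rho(K)}\le\Delta^2n^{-\ell/d}.
\end{equation}
In the first case this is because $\rho(K)\ge\ell/d$. In the second it is because $\rho(K)\ge(\ell-1)/m_2(J)$ and $h=O(1)$.

We now define the planted sequence. Take $m$ \emph{slots} of each type, and order all the slots linearly. For a slot $i$ of type $F$ write $\Omega_i=\Omega_F$. Independently choose a uniform permutation $\varphi$ and a uniform type-preserving injection $\sigma$ from blocks to slots. Slots in the image of $\sigma$ are \emph{occupied}, and the others are \emph{idle}. Put $y_{\sigma(b)}=\varphi\circ b$ for every block $b$, and give each idle slot $i$ an independent uniform value $y_i\in\Omega_i$.

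Fix a slot $j$ of a type $F$ with $h_F>0$. An \emph{assignment} $s$ specifies a copy $s_i\in\Omega_i$ for each $i$ in some set $S(s)$ of slots preceding $j$. For two assignments put
$$\langle s,s'\rangle=\prod_{i\in S(s)\cap S(s')}|\Omega_i|\,\one[s_i=s'_i].$$
For $x\in\Omega_j$, let $\nu_x$ be the law of the restriction of $y$ to the occupied slots preceding $j$, given that $j$ is occupied and $y_j=x$. The next lemma is the Riordan-type calculation that we need.

\begin{lemma}\label{lem:overlap}
For every integer $k\ge1$ the following holds if $C_1$ is large enough. Let $s$ be an assignment with $|S(s)|\le kh$ in which each vertex lies in at most $k\Delta$ of the copies $s_i$. If $s'$ has law $\nu_x$ and $i_0\in S(s)$, then
$$\E\langle s,s'\rangle=O(1)\qquad\text{and}\qquad\E\big[\langle s,s'\rangle\one[i_0\in S(s')]\big]=O(n^{-c}).$$
\end{lemma}

We first prove Lemma \ref{lem:overlap} and then deduce Lemma \ref{lem:key}.

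\begin{proof}[Proof of Lemma \ref{lem:overlap}]
In this proof $C$ denotes constants that depend on $k,\Delta,\T$ but not on $C_1\ge1$. Put $w=m/n^2$ and $s_j=x$, and identify a set of slots with the corresponding family of copies $s_i$. Condition on the block $b_j$ in slot $j$. Let $R$ be the set of occupied slots in $S(s)$. Given $R$, the blocks $(b_i)_{i\in R}$ in these slots form a uniform type-preserving injection into the blocks other than $b_j$.

We have $\langle s,s'\rangle=\prod_{i\in R}|\Omega_i|$ if $\varphi\circ b_i=s_i$ for all $i\in R\cup\{j\}$, and $\langle s,s'\rangle=0$ otherwise. Call the injection \emph{feasible} if some permutation satisfies these equations. Suppose that $R$ covers $u$ vertices outside $x$. For a feasible injection, the equations hold with probability
$$1/(n-v(x))_u\le n^{-u}\exp\big(C(|R|+1)^2/n\big),$$
where we used $(n)_a\ge n^ae^{-a^2/n}$ for $0\le a\le n$.

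Split $R\cup\{j\}$ into connected components. Let $K_0\cup\{j\}$ be the component of $j$. Let $K_1,\dots,K_g$ be the other components with at least two slots, which we call \emph{clusters}. Put $T=K_0\cup\dots\cup K_g$, so that the slots in $R\setminus T$ are isolated. By the definition of $\rho$,
$$n^{-u}\prod_{i\in R}|\Omega_i|\le n^{2|K_0|-\rho(K_0\cup\{j\})}\prod_{a=1}^gn^{2|K_a|-2-\rho(K_a)}.$$

A feasible injection has at most $h^g\Delta^{|T|}$ possible restrictions to $T$. Indeed, there are at most $h$ choices for the first block of each cluster, and in a suitable order every other block must contain an already determined vertex of $H$. Let $a_F$ be the number of slots of type $F$ in $T$, and let $h'_F$ be the number of blocks of type $F$ other than $b_j$. Each restriction has probability $1/\prod_F(h'_F)_{a_F}$. On the other hand, for a fixed set $T$,
$$\P[T\subseteq R]\le(2/m)^{|T|}\prod_F(h'_F)_{a_F}.$$
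The falling factorials cancel, and summing over $T$ gives
\begin{equation}\label{eq:sum}
\E\langle s,s'\rangle\le\sum_TA_T\Big(\frac{2\Delta}w\Big)^{|T|}n^{-\rho(K_0\cup\{j\})}\prod_{a=1}^ghn^{-2-\rho(K_a)},
\end{equation}
where $A_T=\E[\exp(C(|R|+1)^2/n)\mid T\subseteq R]$. Only sets $T$ that admit a feasible injection occur. Hence \eqref{eq:sparse} applies to their clusters, and to $K_0\cup\{j\}$ when $K_0\neq\emptyset$.

Next we bound $A_T$. Let $X=|R\setminus T|$. Since $m\ge n^{3/2}$,
$$\P[X=a\mid T\subseteq R]\le\binom{kh}a\Big(\frac{2h}m\Big)^a\le\Big(\frac{C\sqrt n}a\Big)^a.$$
The function $\exp(2C(a+1)^2/n)$ is bounded for $a=O(\sqrt n)$, and it is at most exponential in $a$ for $a\le h\le\Delta n$. Its expectation at $a=X$ is therefore bounded. Using $(|R|+1)^2\le2|T|^2+2(X+1)^2$ and $|T|\le\Delta n$, we obtain $A_T\le C^{|T|+1}$.

Thus, up to a constant, each term of \eqref{eq:sum} is at most a product of weights. The weight of $K_0$ is $(C/w)^{|K_0|}n^{-\rho(K_0\cup\{j\})}$, which equals $1$ if $K_0=\emptyset$. The weight of a cluster $K$ is $(C/w)^{|K|}hn^{-2-\rho(K)}$. Each slot meets at most $C$ others, so at most $C^\ell$ connected sets of $\ell$ slots contain a given slot. Choose $C_1$ so large that $\xi=Cn^{-1/d}/w\le1/2$. By \eqref{eq:sparse}:
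\begin{itemize}
\item the nonempty sets $K_0$ have total weight at most $n^{-c}\sum_{\ell\ge1}\xi^\ell\le n^{-c}$;
\item all clusters have total weight at most $k\Delta^2\sum_{\ell\ge2}\xi^\ell=O(1)$;
\item the clusters containing $i_0$ have total weight at most $(Ch/m)\sum_{\ell\ge2}\xi^{\ell-1}=O(n^{-1/2})$.
\end{itemize}
The sum over families of clusters is at most the exponential of their total weight. This proves the first estimate.

For the second estimate, the terms with $i_0\in T$ contribute $O(n^{-c})$ by the three bounds above. In the terms with $i_0\notin T$, the condition $i_0\in R$ allows us to replace $A_T$ by $(2h/m)A_{T\cup\{i_0\}}$. These terms contribute $O(n^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}]
We generate $y$ from the supply one slot at a time. At slot $j$ put $g_j(x)=|\Omega_j|\,\P[y_j=x\mid y_{<j}]$. Read entries from the stream of the same type, accepting an entry $x$ with probability $g_j(x)/\max g_j$, until one is accepted. This entry is $y_j$. When all slots are filled, sample $(\varphi,\sigma)$ from its conditional law given $y$.

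Delete the rejected entries and the entries in occupied slots, and let $r_F$ be the number of rejected entries of type $F$. The triple $(\varphi,\sigma,y)$ has the planted law, and the unread entries are independent of it. The idle values are independent and uniform even given $(\varphi,\sigma)$. So we have a thinning that satisfies (i) and (iii), and it remains to bound $\E r_F$.

Fix a slot $j$ of type $F$, and let $\theta=h_F/m$. The expected number of rejections at $j$ is $\E\max g_j-1$, which is zero if $h_F=0$. Let $z=(z_i)_{i<j}$ have independent uniform coordinates, and put
$$L_s(z)=\prod_{i\in S(s)}|\Omega_i|\,\one[z_i=s_i],\qquad Z_x(z)=\E_{s\sim\nu_x}L_s(z).$$
Then $Z_x$ is the density of $y_{<j}$ with respect to $z$, given that $j$ is occupied and $y_j=x$. In particular $\E_zZ_x=1$. Splitting according to whether $j$ is idle gives
\begin{equation}\label{eq:waste}
\E\max g_j=\sum_{\zeta}\max_x|\Omega_j|\,\P[y_{<j}=\zeta,\ y_j=x]=1-\theta+\theta\,\E_z\max_xZ_x.
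\end{equation}

Let $A=2\Delta\max_{F'\in\T}v(F')$, and fix an even $k\ge A(A+1)/c$. We claim that for all $x,x'\in\Omega_j$,
\begin{equation}\label{eq:moment}
\E_z(Z_x-Z_{x'})^k=O(n^{-A}).
\end{equation}
Since $|\Omega_j|\le n^{A-1}$, summing \eqref{eq:moment} over $x$ with $x'$ fixed gives $\E_z\max_xZ_x\le1+O(n^{-1/k})$. Summing \eqref{eq:waste} over the $m$ slots of type $F$ then proves (ii) with $\eta=1/(2k)$.

To prove \eqref{eq:moment}, let $V_0$ be the set of vertices of $x$ and $x'$. Take a permutation $\pi$ supported on $V_0$ with $\pi\circ x=x'$. If $s$ has law $\nu_x$, then $\pi s$ has law $\nu_{x'}$. Hence, for independent $s^1,\dots,s^k$ with law $\nu_x$,
$$\E_z(Z_x-Z_{x'})^k=\E\,\E_z\prod_{a=1}^k(L_{s^a}-L_{\pi s^a}).$$
Call a slot $i\in S(s)$ \emph{special} for $s$ if $s_i$ meets $V_0$. Each $s^a$ has at most $A$ special slots. The assignments $s^a$ and $\pi s^a$ have the same special slots and agree on all others. Suppose that no special slot of some $s^a$ is used by another of the $k$ assignments. Averaging over the coordinates of $z$ in those slots then shows that the inner expectation is zero.

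We may therefore restrict to the event $\mathcal E$ that every assignment shares one of its special slots with another assignment. Expanding the product, it suffices to bound $2^k$ terms of the form
\begin{equation}\label{eq:terms}
\E\Big[\one_{\mathcal E}\,\E_z\prod_aL_{s^a}\Big]=\E\Big[\one_{\mathcal E}\prod_a\langle s^1\cup\dots\cup s^{a-1},s^a\rangle\Big].
\end{equation}
Here the $s^a$ are independent, each has law $\nu_x$ or $\nu_{x'}$, and the product is zero unless they agree on common slots.

Call $a$ a \emph{follower} if $s^a$ uses a special slot of an earlier assignment. Suppose that $\mathcal E$ holds and the assignments agree. If $a$ is not a follower, then it is the first user of a shared special slot, and the second user of that slot is a follower. Each follower has at most $A$ special slots, so there are at least $k/(A+1)$ followers.

Fix the set of followers, and take expectations in \eqref{eq:terms} in the order $a=k,\dots,1$. By Lemma \ref{lem:overlap}, every index contributes $O(1)$. Every follower contributes $O(n^{-c})$, because the earlier assignments have at most $kA$ special slots. So \eqref{eq:terms} is $O(n^{-ck/(A+1)})$, which proves \eqref{eq:moment}.
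\end{proof}

To make successive copies edge-disjoint, we must also remove the entries that overlap $\varphi(H)$, again without biasing the supply.

\begin{lemma}\label{lem:clean}
Let $H\in\mathcal H(n,\Delta)$ have at least one edge, let $M=o(n^2)$, and let $\varphi$ be a uniform permutation independent of a supply. There is a thinning that deletes every entry which is among the first $M$ of its stream and shares an edge with $\varphi(H)$. The expected number of deleted entries is $O(Me(H)/n^2)$.
\end{lemma}

\begin{proof}
Call a copy \emph{clean} if it shares no edge with $\varphi(H)$. The proportion of unclean copies in $\Omega_F$ does not depend on $\varphi$, and it is at most $e(F)e(H)/N$. Read each stream until $M$ clean entries have been found, and delete the unclean entries read. Their expected number is $O(Me(H)/n^2)$. List the clean entries found as $z_1,z_2,\dots$, one type after another.

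Let $\Gamma$ be the union of $z_1,\dots,z_{j-1}$. Given these entries, $\varphi$ is uniform among the permutations with $\varphi(H)\cap\Gamma=\emptyset$. Suppose that $\Gamma$ has maximum degree at most $n/(10\Delta)$. For every such permutation and every vertex $u$, there are at least $n/2$ non-neighbours $u'$ of $u$ in $H$ for which exchanging $\varphi(u)$ and $\varphi(u')$ preserves the condition. Apply this switching at both ends of an edge $uv$ of $H$. It shows that $(\varphi(u),\varphi(v))$ takes any given value with conditional probability at most $4/n^2$. If $z_j$ has type $F$, then for every $x\in\Omega_F$ we therefore have
$$\P[z_j=x\mid z_{<j}]\ge\frac{\P[x\text{ is clean}\mid z_{<j}]}{|\Omega_F|}\ge\frac{a}{|\Omega_F|},\qquad\text{where } a=1-\frac{8e(F)e(H)}{n^2}.$$
When $z_j=x$, keep it with probability $a/(|\Omega_F|\,\P[z_j=x\mid z_{<j}])$. Given the earlier entries and decisions, $z_j$ is kept with probability $a$, and if kept it is uniform.

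If the degree of $\Gamma$ ever exceeds $n/(10\Delta)$, delete all the remaining $z_j$. Given $\varphi$, the $z_j$ are independent and the expected degrees are $o(n)$, so this has probability $e^{-\Omega(n)}$ by Chernoff's bound. The kept entries, followed by the unread ones, form a supply, and the expected loss is as claimed.
\end{proof}

\subsection{Producing the small dense graphs}\label{sec:dense}

We now show that the initial segment of a stream can be found in a random graph with almost no spare edges.

\begin{lemma}\label{lem:tiles}
Let $\alpha>0$ and $d\ge2$. Let $F$ be a tile such that either $m_2(F)<d$, or $F=K_r$ and $d=(r+1)/2$. There is a $C_2$ such that the following holds whenever $M\le n^2$ and
$$qN\ge(1+\alpha)e(F)M+C_2n^{2-1/d}.$$
An $F$-stream can be coupled with $G_{n,q}$ so that whp its first $M$ entries are subgraphs of $G_{n,q}$.
\end{lemma}

The hard case is $F=K_r$. It rests on the following comparison, which says that a random clique is worth little more than $\binom r2$ random edges.

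\begin{lemma}\label{lem:clique}
Let $r\ge3$, $\kappa=\binom r2$ and $\alpha>0$. There is a $w=O(n^{-2/(r+1)})$ with the following property. Let $W=G_{n,w}$, let $Q$ be a uniform $r$-clique of $K_n$, and let $e$ be a uniform pair, all independent. Then every increasing function $f$ with values in $[0,1]$ satisfies
$$\E[f(W\cup Q)-f(W)]\le(1+\alpha)\kappa\,\E[f(W+e)-f(W)]+n^{-3}.$$
\end{lemma}

\begin{proof}
We may assume $\alpha<1$, and it is enough to obtain the factor $1+7\alpha$. All cliques below have $r$ vertices. Let $D=\binom{n-2}{r-2}$. A \emph{completion} of a pair $e$ in a graph $Y$ is a clique $Q\ni e$ with $Q-e\subseteq Y$. Let $X_e(Y)$ be the number of completions.

The constants $C_0$ and $L$ below depend only on $r$. Put
$$\lambda_2=(L+C_0)/\alpha,\qquad\delta=\min\{\alpha2^{-\kappa},(4\kappa\lambda_2)^{-2}\},$$
and let $\lambda_1$ be a sufficiently large constant in terms of these. Define $w_i$ by $Dw_i^{\kappa-1}=\lambda_i$. Let $W=W_1\cup W_2$, where the $W_i=G_{n,w_i}$ are independent. For $3\le s<r$ we have
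\begin{equation}\label{eq:bal}
n^{s-2}w_i^{\binom s2-1}=\Omega(n^{1/(r+1)})\qquad\text{and}\qquad n^{r-s}w_i^{\kappa-\binom s2}=O(n^{-1/(r+1)}).
\end{equation}

Let $\tau$ be an independent uniform integer in $[(1+\alpha)\lambda_1,(1+2\alpha)\lambda_1]$. Call a pair $e$ \emph{heavy} if $X_e(W_1)>\tau$. Let $\mathcal D$ be the family of cliques of $K_n$ that contain a heavy pair. Let $\mathcal A_e$ be the family of cliques that contain $e$ and a heavy pair other than $e$.

\medskip
{\bf Typical properties.} With probability $1-O(n^{-r-4})$, the following hold for every pair $e$ and every possible value of $\tau$.
\begin{enumerate}[(P1)]
\item Let $0\le j\le\kappa-2$. Let either $i=1$ and $\mathcal A$ be the family of all cliques containing $e$, or $i=2$ and $\mathcal A=\mathcal A_e$. Then
$$\frac1{Dw_i^j}\sum_{Q\in\mathcal A}\binom{|W_i\cap(Q-e)|}j\le\binom{\kappa-1}j\frac{|\mathcal A|}D+o(1).$$
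\item For $i=1,2$, each vertex outside $e$ lies in at most $C_0$ completions of $e$ in $W_i$.
\item $|\mathcal A_e|\le\delta D$.
\item The members of $\mathcal D$ contained in $W_2$ can each be assigned to one of their edges so that no edge receives more than $L$ of them.
\end{enumerate}

For (P1), note that $\mathcal A$ is independent of $W_i$, and that the main term on the right is the expectation of the polynomial on the left. Differentiate with respect to $\ell\ge1$ edges that, together with $e$, span $s$ vertices. The expected derivative is $O(n^{2-s}w_i^{-\ell})$. This is $O(n^{-1/(r+1)})$, by \eqref{eq:bal} if $s<r$, and because $\ell\le\kappa-2$ if $s=r$. So Theorem \ref{thm:KV} applies.

Property (P2) is trivial for $r=3$. For larger $r$, put $a=(r+1)(2r+4)$ and $C_0=r!a^r$. If (P2) fails, then the vertex sets of some $a$ completions of one pair form a sunflower whose kernel has $s$ vertices, with $3\le s<r$. By \eqref{eq:bal}, the expected number of such configurations is $O(n^{r}n^{-a/(r+1)})=O(n^{-r-4})$.

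For (P3), the variance of $X_e(W_1)$ is at most $\lambda_1+o(1)$ by \eqref{eq:bal}. So a given pair is heavy with probability at most $\delta_0=2/(\alpha^2\lambda_1)$. Fix a vertex $v$. For each heavy pair $vx$, choose as a witness the union of $Q-vx$ over $\tau+1$ completions $Q$ of $vx$.

Given (P1), an edge $g$ lies in only $O(1/w_1)$ of these witnesses. Indeed, fix an end $z\ne v$ of $g$. If $g$ lies in the witness for $vx$ and $x\notin g$, then $x$ lies in a clique $Q\ni vz$ with $|W_1\cap(Q-vz)|\ge\kappa-2$. By (P1) there are $O(Dw_1^{\kappa-2})=O(1/w_1)$ such cliques.

Let $y=\lceil\log^2n\rceil$. If $v$ lies in at least $4\delta_0n$ heavy pairs, then a greedy choice gives at least $(2\delta_0n)^y$ sequences of $y$ heavy pairs at $v$ with disjoint witnesses. By the BK inequality, the expected number of such sequences is at most $(\delta_0n)^y$. So with probability $1-n^{-\omega(1)}$ every vertex lies in fewer than $4\delta_0n$ heavy pairs. Then $|\mathcal A_e|\le5\kappa\delta_0D\le\delta D$.

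For (P4), condition on $W_1$ and $\tau$, and assume (P3). A \emph{chain} of length $\ell$ is a sequence $f_0,Q_1,f_1,\dots,Q_\ell,f_\ell$ with the following properties. Each $Q_i\in\mathcal D$ is contained in $W_2$ and contains the edges $f_{i-1}$ and $f_i$. The $r-2$ vertices of $Q_i$ outside $f_{i-1}$ are new, and $f_i$ contains one of them.

Call step $i$ \emph{rare} if $Q_i\in\mathcal A_{f_{i-1}}$. If step $i+1$ is not rare, then $f_i$ is heavy, and so step $i$ is rare. Hence at least $\lfloor\ell/2\rfloor$ steps are rare, and the expected number of chains of length $\ell$ is at most
$$N(2\kappa\lambda_2)^\ell\delta^{\lfloor\ell/2\rfloor}=O(n^22^{-\ell}).$$
In particular, we may assume that there is no chain of length $y$.

Repeatedly choose an edge that lies in between $1$ and $L$ unassigned members of $\mathcal D$ in $W_2$, and assign those members to it. If (P4) fails, this leaves a nonempty family $\mathcal C$ in which every edge of a member lies in more than $L$ members. Take a maximal chain in $\mathcal C$, of length $\ell<y$ and with vertex set $U$. Every member of $\mathcal C$ through $f_\ell$ has a further vertex in $U$. By (P2), we can select $L'=\lfloor L/(rC_0)\rfloor-1$ of them that are pairwise vertex-disjoint outside $f_\ell$ and meet $Q_\ell$ only in $f_\ell$.

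Suppose that a selected clique has $s\ge3$ vertices in $U$. It has at least $\kappa-\binom s2+1$ edges outside the chain: those not inside $U$, and one that joins a new vertex of $f_\ell$ to $U\setminus V(Q_\ell)$. Given the chain, the expected number of such selections is therefore at most
$$\Big(\sum_{s=3}^r|U|^{s-2}n^{r-s}w_2^{\kappa-\binom s2+1}\Big)^{L'}\le n^{-L'/(r+1)}.$$
The expected total number of chains is $O(n^2)$. So (P4) follows once $L'\ge(r+1)(r+6)$.

\medskip
{\bf Adding a clique edge by edge.} Let $Y=G_{n,q}$ and let $g$ be an increasing function. For each clique $Q$ and each graph $Y_0$ edge-disjoint from $Q$, suppose that we either \emph{ignore} $(Q,Y_0)$ or specify a possibly random ordering of the edges of $Q$. Define the \emph{load} of a pair $e\notin Y$ by
$$\Lambda_e=\frac1D\sum_{Q\ni e}q^{-|Y\cap Q|}\,\P\big[\text{the ordering for $(Q,Y\setminus Q)$ starts with the edges of $Y\cap Q$, then $e$}\big],$$
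where the probability refers only to the ordering and ignored terms are zero. For $e\in Y$ put $\Lambda_e=0$. We claim that, for uniform $Q$ and $e$,
\begin{equation}\label{eq:load}
\E\big[\one[(Q,Y\setminus Q)\text{ is not ignored}]\,(g(Y\cup Q)-g(Y))\big]\le\frac{\kappa}{(1-q)^\kappa}\,\E\big[\Lambda_e\,(g(Y+e)-g(Y))\big].
\end{equation}
To see this, bound $g(Y)$ below by $g(Y\setminus Q)$, and write $g(Y\cup Q)-g(Y\setminus Q)$ as a telescoping sum along the ordering. For every initial segment $S\subseteq Q$ we have
$$\P[Y\setminus Q=Y_0]\le q^{-|S|}(1-q)^{-\kappa}\,\P[Y=Y_0\cup S].$$
Collecting terms and using $D/\binom nr=\kappa/N$ gives \eqref{eq:load}.

We apply \eqref{eq:load} twice. First take $Y=W_1$ and $g(Y)=f(Y\cup W_2)$, conditionally on $W_2$ and $\tau$. Ignore $(Q,Y_0)$ if some edge of $Q$ has more than $\tau$ completions in $Y_0$, and otherwise order $Q$ uniformly. Call the resulting load $\Lambda^1_e$.

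Second, take $Y=W_2$ and $g(Y)=f(W_1\cup Y)$, conditionally on $W_1$ and $\tau$. Ignore the cliques outside $\mathcal D$. For every graph, fix an assignment of the members of $\mathcal D$ in it to their edges which minimizes the largest number received by an edge. For $Q\in\mathcal D$, put last the edge to which $Q$ is assigned in $Y_0\cup Q$. If any other edge of $Q$ is heavy, put one such edge first. Order the rest arbitrarily. Call the resulting load $\Lambda^2_e$.

A clique that is ignored the first time belongs to $\mathcal D$. Hence
\begin{equation}\label{eq:both}
\E[f(W\cup Q)-f(W)]\le(1+o(1))\kappa\,\E\big[(\Lambda^1_e+\Lambda^2_e)(f(W+e)-f(W))\big].
\end{equation}

\medskip
{\bf Bounding the loads.} Assume (P1)--(P4), and write $X_e=X_e(W_1)$. A uniform ordering starts with a given set of $j$ edges and then $e$ with probability $1/(\kappa\binom{\kappa-1}j)$. So (P1) gives
$$\Lambda^1_e\le\frac{\kappa-1}\kappa+\frac{X_e}{\kappa\lambda_1}+o(1).$$
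By (P2), deleting a clique through $e$ destroys at most $rC_0$ completions of $e$. So all cliques through $e$ are ignored if $X_e>\tau+rC_0$, and therefore
$$\Lambda^1_e\le(1+3\alpha)\,\one[X_e\le\tau+rC_0].$$

Now consider $\Lambda^2_e$ for $e\notin W_2$. Extend the assignment in (P4) to $W_2+e$ by sending each new clique to an edge other than $e$. By (P2), no edge receives more than $L+C_0$ cliques. Thus $e$ is last in at most $L+C_0$ of its completions, and the completions contribute at most $(L+C_0)/\lambda_2=\alpha$ to $\Lambda^2_e$.

The other members of $\mathcal A_e$ contribute at most $2^\kappa\delta+o(1)\le\alpha+o(1)$, by (P1) and (P3). In every remaining clique, $e$ is the only heavy pair, so it is first or last. Such a clique is not a completion, so it contributes only if it is edge-disjoint from $W_2$, and then at most $1/D$. Therefore
$$\Lambda^2_e\le\one[X_e>\tau]+2\alpha+o(1).$$

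The two indicators both equal $1$ for at most $rC_0$ values of $\tau$. As $\lambda_1$ is large, the average of $\Lambda^1_e+\Lambda^2_e$ over $\tau$ is at most $1+6\alpha+o(1)$. Finally, the loads are always at most $w_i^{-\kappa}=O(n^r)$, so the failure of (P1)--(P4) contributes $O(n^{-4})$ to \eqref{eq:both}. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tiles}]
A Poisson number of independent uniform pairs, with mean $qN$, forms a copy of $G_{n,1-e^{-q}}$, which can be coupled inside $G_{n,q}$. This settles the case $F=K_2$.

Suppose next that $m_2(F)<d$. Apply the last part of Lemma \ref{lem:key}, with $J=F$, to a $K_2$-stream $M$ times in succession. By (i), the resulting labelled copies of $F$ are independent and uniform. By (ii), (iii) and Markov's inequality, whp they use only the first $m+(1+\alpha/2)e(F)M$ entries of the stream. If $C_2$ is large, this is whp less than the Poisson number above.

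Finally, let $F=K_r$. Choose $0<\alpha'<1$ with $(1+\alpha')^2\le1+\alpha$, and take $W$ from Lemma \ref{lem:clique} for $\alpha'$. Put $\mu=(1+\alpha')M+n$. For $s\in[0,1]$, let $G_s$ be the union of three independent graphs:
\begin{itemize}
\item the graph $W$;
\item a Poisson number of uniform cliques, with mean $(1-s)\mu$;
\item a Poisson number of uniform pairs, with mean $s(1+\alpha')\kappa\mu$.
\end{itemize}
For every increasing $f$ with values in $[0,1]$,
$$\frac{d}{ds}\E f(G_s)=(1+\alpha')\kappa\mu\,\E[f(G_s+e)-f(G_s)]-\mu\,\E[f(G_s\cup Q)-f(G_s)]\ge-\mu n^{-3}.$$
The inequality is Lemma \ref{lem:clique}, applied conditionally on the two Poisson parts. Since $\mu=O(n^2)$, Theorem \ref{thm:Str} gives a coupling in which whp $G_0\subseteq G_1$. If $C_2$ is large, $G_1$ can be coupled inside $G_{n,q}$. Whp at least $M$ cliques are used to form $G_0$. Labelling them uniformly, and continuing with independent copies, gives the required stream.
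\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:sparse}}

\begin{proof}
By passing to subsequences, we may assume that either $p$ is bounded away from zero or $p=o(1)$. The first case is Theorem \ref{thm:dense}, so let $p=o(1)$. We may also assume that every $H_i$ has an edge.

For Theorem \ref{thm:main}, put $d=(\Delta+2)/2$ and take $\T$ from Lemma \ref{lem:par}. For Theorem \ref{thm:sparse}, take $\T=\{K_2\}$. In either case $p\ge Cn^{-1/d}$, every $H_i$ has a $d$-sparse $\T$-tiling, and Lemma \ref{lem:tiles} applies to every tile in $\T$.

Let $T_F$ be the total number of blocks of type $F$ in these tilings, so that $\sum_Fe(F)T_F\le(1-\eps)pN$. Let $\alpha>0$ be small in terms of $\eps$ and $\T$, and put
$$M_F=T_F+\lceil\alpha pn^2\rceil,\qquad q_F=\frac{(1+\alpha)e(F)M_F+C_2n^{2-1/d}}N.$$
If $C$ is large enough, then $\sum_Fq_F\le p$, and the number $m$ from Lemma \ref{lem:key} is at most $\alpha pn^2/2$. Let $M=\max_FM_F=O(pn^2)$.

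\medskip
{\bf Round $0$.} Couple independent graphs $G_{n,q_F}$, one for each $F\in\T$, inside $G_{n,p}$. Applying Lemma \ref{lem:tiles} to each of them gives a supply. Call the first $M_F$ entries of its $F$-stream \emph{early}. Whp all early entries are subgraphs of $G_{n,p}$.

\medskip
{\bf Round $i$, for $1\le i\le t$.} Apply Lemma \ref{lem:key} to $H_i$ and the current supply, obtaining a permutation $\varphi_i$. The thinned supply is independent of $\varphi_i$, so we can apply Lemma \ref{lem:clean} to it with $H_i$, $\varphi_i$ and $M$. The result is again a supply, and we pass it to the next round.

\medskip
Over all rounds, the $F$-stream loses $T_F$ entries plus a nonnegative number of further entries. The expectation of the latter is at most
$$n^{-\eta}T_F+O\Big(\frac M{n^2}\sum_ie(H_i)\Big)=o(pn^2).$$
By Markov's inequality, whp the total loss is at most $T_F+\alpha pn^2/2$ for every $F$. In that case, Lemma \ref{lem:key}(iii) shows that the image under $\varphi_i$ of a block of type $F$ has position at most $m+T_F+\alpha pn^2/2\le M_F$ in the original stream. It is thus an early entry, and hence $\varphi_i(H_i)\subseteq G_{n,p}$ for every $i$.

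Finally, an early entry stays among the first $M$ entries of its stream until it is deleted. So every early entry that survives round $i$ is edge-disjoint from $\varphi_i(H_i)$. The copies $\varphi_1(H_1),\dots,\varphi_t(H_t)$ are therefore pairwise edge-disjoint.
\end{proof}

\end{document}
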